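\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}{Definition}
\newtheorem{Question}{Question}

\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Zbold}{\mathbb{Z}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\qed}{\hfill\rule{2mm}{2mm}\vspace{0.15in}}
\newcommand{\proof}{\noindent\emph{Proof:}\ }

\title{{\bf On the Boundary of Finite Clusters, Local Uniqueness and Slabs
for Percolation on Transitive Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Pete's conjecture that, on every transitive graph and at every
supercritical parameter, the exterior boundary of a suitable fixed
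neighborhood of a finite cluster has an exponential tail. The estimate behind
this has two further consequences. On finitely presented one-ended graphs,
local uniqueness fails with exponentially small probability throughout the
regime $p>p_u$. In any amenable group, the Grimmett--Marstrand theorem holds
for slabs around any finitely presented one-ended subgroup. We also give a
negative answer to a question of Bandyopadhyay, Steif and Tim\'ar on
translates of finite sets.
\end{abstract}

\section{Introduction}
\label{Sec:Intro}

Much of what is known about supercritical percolation on $\Zbold^d$ comes from
the slab theorem of Grimmett and Marstrand \cite{GM}, from the local uniqueness
of large clusters which it implies, and from the surface order estimates of
Kesten and Zhang \cite{KZ}. The classical proofs renormalize the lattice using
boxes. Since \cite{BS}, it has been a basic problem to decide what remains of
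this theory on an arbitrary transitive graph, where no such renormalization is
available. Below, $C$ is the open cluster of a fixed vertex $o$ in Bernoulli
bond percolation.

Bandyopadhyay, Steif and Tim\'ar \cite{BST} asked whether amenability decides
if the size of a finite supercritical cluster has an exponential tail. This is
now understood. Hermon and Hutchcroft \cite{HH} proved exponential decay on all
nonamenable transitive graphs. Let $\Phi(n)$ be the least number of edges
leaving a finite set of at least $n$ vertices. On every transitive graph, for
$p_c<p<1$, there are $a,c>0$ such that
\begin{equation}
\label{Equ:Volume}
e^{-a\Phi(n)}\le \Pbb_p\left(n\le |C|<\infty\right)\le e^{-c\Phi(n)}
\qquad \forall\, n\ge 1 .
\end{equation}
The lower bound is from \cite[Comment 9]{EST}. The upper bound is the recent
supercritical sharpness theorem of Diskin, Easo, Radhakrishnan, Sudakov and
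Tassion \cite{DERST}.

Section 4 of \cite{BST} records a conjecture of Pete, according to which
amenability plays no role once a cluster is measured by its boundary. Write
$\partial_k^+C$ for the exterior boundary of the $k$-closure of $C$, that is,
of the set of vertices within distance $k$ of $C$. Our first theorem proves
this conjecture.

\begin{Theorem}
\label{Thm:Pete}
Let $G$ be a transitive graph and let $p>p_c$. For every sufficiently large $k$
there is $c>0$ such that
\[
\Pbb_p\left(|C|<\infty,\ |\partial_k^+C|\ge n\right)\le e^{-cn}
\qquad \forall\, n\ge 1 .
\]
\end{Theorem}

For $\Zbold^d$ this goes back to \cite{KZ}, where it is also shown that the
closure cannot be omitted. For nonamenable graphs it is immediate from
\cite{HH}, so the content of the theorem is the amenable case. The closest
general result is \cite[Theorem 2]{DERST}, which gives an exponential tail for
the \emph{smallest} cutset separating a finite cluster from infinity.
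Theorem \ref{Thm:Pete} implies that statement for $C$, and is stronger: a large
cavity with a narrow mouth contributes its whole wall to $\partial_k^+C$, while
the smallest cutset can simply close the mouth.

One consequence is that a large finite cluster looks like a droplet on every
transitive graph. After taking its closure and filling the holes, it solves
the isoperimetric problem up to a constant factor.

\begin{Corollary}
\label{Cor:Droplet}
Let $G$ be transitive and let $p_c<p<1$. There are $k$ and $A$ such that
\[
\Pbb_p\left(|\partial_k^+C|\ge A\,\Phi(n)\ \Big|\ n\le|C|<\infty\right)
\le e^{-\Phi(n)}\qquad\forall\, n\ge1 .
\]
\end{Corollary}

We next turn to local uniqueness. Let $p_u$ be the threshold above which the
infinite cluster is unique, so that $p_u=p_c$ on amenable graphs. We call a
graph \emph{finitely presented} if its cycle space is generated by cycles of
bounded length. Cayley graphs of finitely presented groups are the main
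examples. Let $B_n$ be the ball of radius $n$ around $o$.

\begin{Theorem}
\label{Thm:Unique}
Let $G$ be a finitely presented one-ended transitive graph and let $p>p_u$.
There is $c>0$ such that, for all large $n$, with probability at least
$1-e^{-cn}$ at most one cluster of the percolation restricted to $B_n$ contains
both a vertex of $B_{cn}$ and a vertex at distance $n$ from $o$.
\end{Theorem}

For $p_c<p<p_u$ the probability of this event tends to $0$, since there are
then infinitely many infinite clusters. So the theorem says that the transition
at $p_u$ is sharp. Estimates of this type are known for $\Zbold^d$, as a
consequence of \cite{GM}, and for graphs of polynomial growth \cite{CMT}. For
$p$ near $1$ they follow from the method of \cite{BB}. We know of no earlier
result covering all $p>p_u$ at this level of generality, even for amenable
graphs.

Our third theorem concerns slabs. A graph $H$ \emph{lies in} $G$ if its
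vertices are vertices of $G$ and its edges join vertices at bounded distance in
$G$. For instance, a Cayley graph of a finitely generated subgroup lies in
every Cayley graph of the ambient group. The \emph{slab} $B_r(H)$ is the
subgraph of $G$ induced on the vertices within distance $r$ of $H$.

\begin{Theorem}
\label{Thm:Slab}
Let $G$ be transitive. Let $H$ be a connected, finitely presented, one-ended
graph which lies in $G$ and has a bi-infinite geodesic. Then
\[
\lim_{r\to\infty}p_c\left(B_r(H)\right)\le p_u(G).
\]
In particular, if $G$ is amenable, the limit equals $p_c(G)$.
\end{Theorem}

The case $G=\Zbold^d$, $H=\Zbold^2$ is the theorem of \cite{GM}. Related
results for abelian groups and for graphs of polynomial growth are in
\cite{MT,CMT}, and \cite{DERST} gives another proof for $\Zbold^d$. Our proof
needs no reflections, no growth assumption and no block renormalization.

All three theorems come from Proposition \ref{Prop:Key}, whose proof builds on
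\cite{DERST}. There, one fixes a possible cluster $S$ and grows a second
cluster outside it, which touches $S$ many times at a small cost per touch. At
each step one finds an open ball, or seed, that is likely to connect both to
$S$ and to the part already grown. A sprinkling argument from \cite{Hut} then
shows that $S$ is unlikely. The procedure in \cite{DERST} stops after a number
of steps proportional to the smallest cutset, because unsuccessful searches for
seeds may block that cutset.

Our new observation is that uniqueness of the infinite cluster removes this
obstruction. Away from $S$, the probability of connecting to the part already
grown varies slowly. Each search can therefore be confined to a bounded region
which is never needed again, and a single path does the work for which
\cite{DERST} needs many disjoint ones. Moreover, if that path stays near $S$,
the construction needs only a bounded neighborhood of the path. This is what
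lets us work inside a ball or a slab.

\medskip\noindent
{\bf Remark:} Uniqueness is used without any rate, so our constants are not
explicit. We also do not know whether finite presentation is needed in
Theorems \ref{Thm:Unique} and \ref{Thm:Slab}.

\begin{Question}
Does Theorem \ref{Thm:Unique} hold for all one-ended amenable transitive
graphs? If $G$ is amenable, does Theorem \ref{Thm:Slab} hold for every subgraph
$H$ with $p_c(H)<1$?
\end{Question}

Finally, the subadditivity argument in \cite{BST} led its authors to ask
(Question 3 there) whether, in a transitive graph, any two finite subgraphs can
be moved by an automorphism so as to be disjoint and within a bounded distance
of each other. The answer is no, even for connected subgraphs.

\begin{Theorem}
\label{Thm:Touch}
There is an infinite Cayley graph $G$ with the following property. For every
$c$ there are finite connected sets $A$ and $B$ such that, for every
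automorphism $g$ of $G$, either $gA$ meets $B$ or $d(gA,B)>c$.
\end{Theorem}

Section \ref{Sec:Def} collects definitions and standard facts.
Section \ref{Sec:Key} contains the main estimate. We deduce
Theorem \ref{Thm:Pete} and Corollary \ref{Cor:Droplet} in
Section \ref{Sec:Pete}, and Theorems \ref{Thm:Unique} and \ref{Thm:Slab} in
Section \ref{Sec:Slab}. Section \ref{Sec:Touch}, which can be read
independently, proves Theorem \ref{Thm:Touch}.

\section{Definitions and notations}
\label{Sec:Def}

Throughout, $G=(V,E)$ is infinite, connected, locally finite and transitive,
with graph distance $d$. The set of vertices within distance $r$ of a vertex
$x$, or of a set $A$, is $B_r(x)$, or $B_r(A)$. A set of vertices is
\emph{connected} if it induces a connected subgraph. We use three elementary
facts without comment:
\begin{itemize}
\item every vertex of $G$ lies on a bi-infinite geodesic;
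\item a set of $n$ vertices contains at least $n/|B_r|$ vertices at mutual
distances greater than $r$;
\item a connected set with at least $N$ vertices has at least $N$ vertices
within distance $N$ of each of its points.
\end{itemize}

Under $\Pbb_p$ the edges are open independently with probability $p$. We write
``$A\lr A'$ in $D$'' if an open path with all its vertices in $D$ joins $A$ to
$A'$. Paths of length zero are allowed. For $X\subseteq\Omega\subseteq V$, we
let $C_\Omega(X)$ be the set of vertices connected to $X$ in $\Omega$.

The threshold $p_u$ is the infimum of those $p$ for which there is almost
surely exactly one infinite cluster. There is almost surely exactly one for
every $p>p_u$ \cite{HP,Sch}, and $p_u=p_c$ if $G$ is amenable
\cite{BK,GKN}. All our statements are trivial for $p=1$, so we assume $p<1$.

\begin{Definition}
For finite $A\subseteq V$, the set $\partial_k^+A$ consists of the vertices at
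distance $k+1$ from $A$ which belong to an infinite component of
$V\setminus B_k(A)$.
\end{Definition}

This set contains the exterior boundary of $B_k(A)$ in the sense of
\cite{BST}.

\begin{Definition}
A connected graph is \emph{$\lambda$-presented} if each of its cycles is a sum
modulo $2$ of cycles of length at most $\lambda$. It is \emph{finitely
presented} if this holds for some positive integer $\lambda$. It is
\emph{one-ended} if the removal of any finite set of vertices leaves exactly
one infinite component.
\end{Definition}

The next lemma is due to Babson and Benjamini \cite{BB}. The proof is Tim\'ar's
\cite{Tim}.

\begin{Lemma}
\label{Lem:Cut}
Let the vertices of a $\lambda$-presented graph be partitioned into two
connected sets $U$ and $U'$, and let $\Pi$ be the set of vertices of $U$ having
a neighbor in $U'$. Then any two vertices of $\Pi$ are linked by a sequence in
$\Pi$ whose consecutive terms are at distance at most $\lambda$.
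\end{Lemma}

\proof Suppose that $\Pi$ splits into nonempty parts $\Pi_1,\Pi_2$ at distance
greater than $\lambda$. Let $E_i$ be the set of edges from $\Pi_i$ to $U'$.
Since $U$ and $U'$ are connected, some cycle has exactly one edge in each
$E_i$. Hence some cycle of length at most $\lambda$ has an odd number of edges
in $E_1$. It has an even number in $E_1\cup E_2$, so it also meets $E_2$. This
is a contradiction. \qed

\section{Clusters with a long exposed boundary}
\label{Sec:Key}

The following definition involves integers $N\le k_*\le m\le K$, to be chosen
below.

\begin{Definition}
\label{Def:Exposed}
Let $R_0\subseteq\Omega\subseteq V$, where every component of $R_0$ has at
least $N$ vertices. Let $S\subseteq\Omega\setminus R_0$ be a finite connected
set with $|S|\ge N$. A vertex $x$ is \emph{deep} if
$B_{k_*}(x)\subseteq\Omega\setminus S$. It is \emph{close} if $d(x,S)\le m$ and
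$B_K(x)\subseteq\Omega$. We say that $S$ is \emph{$t$-exposed} to $R_0$ in
$\Omega$ if there is a set $\Gamma$ of deep vertices such that
\begin{itemize}
\item[(E1)] every vertex of $\Gamma$ is joined to $R_0$ by a path in $\Gamma$;
\item[(E2)] $\Gamma$ contains $t$ close vertices at mutual distances greater
than $2K$;
\item[(E3)] either all vertices of $\Gamma$ are close, or $\Omega=V$ and
$V\setminus R_0$ is finite.
\end{itemize}
\end{Definition}

\begin{Proposition}
\label{Prop:Key}
Let $p>p_u$. There are $c_0>0$, $N$ and $k_*$, and for each $m\ge k_*$ there is
$K$, such that for all $\Omega$ and $R_0$ as above, all finite
$X\subseteq\Omega$ and all integers $t\ge1$,
\[
\Pbb_p\left(C_\Omega(X)\mbox{ is $t$-exposed to $R_0$ in $\Omega$}\right)
\le e^{-c_0t}.
\]
\end{Proposition}

Fix $q\in(p_u,p)$. Define $\eta$, $p'$ and $\varepsilon$ by
\[
1-p=(1-q)(1-\eta)^3,\qquad 1-p'=(1-q)(1-\eta)^2,\qquad
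(1-\varepsilon)^6=1-\eta .
\]
Choose $\beta\in(0,1]$ with $1-\eta\le(1-q)^\beta$. By Jensen's inequality,
every random variable $T\ge0$ satisfies
\begin{equation}
\label{Equ:Jensen}
\Ebb\left[(1-\eta)^T\right]\le\left(\Ebb\left[(1-q)^T\right]\right)^\beta .
\end{equation}
Finally, choose $\delta\in(0,1/100)$ so small that
\begin{equation}
\label{Equ:Delta}
(6\sqrt\delta)^\beta+2\sqrt\delta\le\varepsilon/2 .
\end{equation}

We first record what we need from uniqueness. Let ${\cal U}(x,r,u)$ be the
event that all vertices of $B_r(x)$ from which an open path leaves $B_u(x)$ are
connected to each other in $B_u(x)$. At any parameter above $p_u$, and for
fixed $r$, the probability of this event tends to $1$ as $u\to\infty$. Indeed,
almost surely, for all large $u$ the finite clusters meeting $B_r(x)$ lie
inside $B_u(x)$, and the remaining vertices of $B_r(x)$ are connected to each
other in $B_u(x)$. For each $r$, fix $u(r)\ge3r$ with
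$\Pbb_q({\cal U}(x,r,u(r)))\ge1-\delta$.

\begin{Lemma}
\label{Lem:Local}
There is $N$ with the following properties.
\begin{itemize}
\item[(a)] If $|A|\ge N$, then $\Pbb_q(A\lr\infty)\ge1-\delta$.
\item[(b)] If $A,A'\subseteq B_r(x)$ have at least $N$ vertices each, then
\[
\Pbb_q\left(A\lr A'\mbox{ in }B_{u(r)}(x)\right)\ge1-3\delta .
\]
\item[(c)] If in addition $B_{u(r)}(x)\subseteq D$ and
$Z\cap B_{u(r)}(x)=\emptyset$, then
\[
\left|\Pbb_q(A\lr Z\mbox{ in }D)-\Pbb_q(A'\lr Z\mbox{ in }D)\right|\le2\delta .
\]
\end{itemize}
\end{Lemma}

\proof Let $\theta=\Pbb_q(o\lr\infty)>0$, and let $\theta_s$ be the probability
that an open path from $o$ leaves $B_s$. Choose $j$ with
$(1-\theta)^j\le\delta/2$, then $s$ with $j(\theta_s-\theta)\le\delta/2$, and
put $N=j|B_{2s+1}|$. A set of size at least $N$ contains $j$ vertices at mutual
distances greater than $2s+1$. The events that these are connected to the
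outside of their $s$-balls are independent, and (a) follows.

For (b), intersect ${\cal U}(x,r,u(r))$ with $\{A\lr\infty\}$ and
$\{A'\lr\infty\}$. For (c), a path from $A$ to $Z$ must leave $B_{u(r)}(x)$. So
on ${\cal U}(x,r,u(r))\cap\{A'\lr\infty\}$, if $A\lr Z$ in $D$ then $A'\lr Z$
in $D$. The same holds with $A$ and $A'$ exchanged. \qed

We can now fix the scales. Note that $|B_N|\ge N$. Let $b$ be the number of
edges inside $B_N$, choose $\ell\ge1$ with $(1-\eta^b)^\ell\le\varepsilon/2$,
and set
\[
r=\ell(2N+1)+N,\qquad k_1=u(r),\qquad k_*=u(k_1+N),\qquad K=u(m+N).
\]
The ball $B_r(x)$ contains $\ell$ disjoint balls of radius $N$, centered along
a geodesic. It also contains $B_N(y)$ for every neighbor $y$ of $x$.

For $S\subseteq\Omega\setminus R_0$, let $\Psi(S)$ be the number of edges from
$S$ to vertices of $\Omega\setminus S$ which are connected to $R_0$ in
$\Omega\setminus S$. We call these edges \emph{touches}.

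\begin{Lemma}
\label{Lem:Touches}
If $S$ is $t$-exposed to $R_0$ in $\Omega$, then
$\Pbb_{p'}(\Psi(S)\ge t)\ge(1-\varepsilon)^{3t}$.
\end{Lemma}

\proof Call the $t$ vertices in (E2) \emph{targets}. We may assume that
$\Omega\setminus R_0$ is finite. In the first case of (E3), this is arranged by
replacing $\Gamma$ with a union of $t$ paths from $R_0$ to the targets, and
$\Omega$ with $S\cup R_0\cup B_K(\Gamma)$. Doing so can only decrease
$\Psi(S)$. We have
\begin{equation}
\label{Equ:Hit}
\Pbb_q\left(B_N(x)\nlr S\cup R_0\mbox{ in }\Omega\right)\le3\delta
\qquad\forall\,x\in\Gamma .
\end{equation}
In the first case of (E3), this is Lemma \ref{Lem:Local}(b) applied to $B_N(x)$
and $S\cap B_{m+N}(x)$. In the second it follows from
Lemma \ref{Lem:Local}(a), since every infinite cluster meets $R_0$.

Let $\omega,\xi,\sigma$ be independent percolations on $\Omega\setminus S$ with
parameters $q,\eta,\eta$. Their union has parameter $p'$. Starting from
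$R=R_0$, we grow a set $R\subseteq\Omega\setminus S$ in steps, and give up as
soon as a step fails. After each successful step the following will hold.
\begin{itemize}
\item[(I1)] Every component of $R$ has at least $N$ vertices, and every vertex
of $R$ is connected to $R_0$ in $\omega\cup\xi\cup\sigma$.
\item[(I2)] Nothing has been revealed about $\omega$ on the edges with no
endpoint in $R$, about $\xi$ on the edges with at most one endpoint in $R$, or
about $\sigma$ on the edges with no endpoint in $B_{2r}(R)$.
\end{itemize}
A target is \emph{reached} if it is within distance $k_1$ of $R$. We stop when
all targets are reached, or when at least $t$ edges join $R$ to $S$.

\medskip\noindent
\emph{Choosing where to search.} Regard the current $R$ as a fixed set, and put
\[
f(y)=\Pbb_q\left(B_N(y)\nlr R\mbox{ in }\Omega\setminus S\right),\qquad
g(y)=\Pbb_q\left(B_N(y)\nlr S\mbox{ in }\Omega\setminus R\right).
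\]
If $x$ is deep and $d(x,R)\le k_1$, then Lemma \ref{Lem:Local}(b), applied to
$B_N(x)$ and $R\cap B_{k_1+N}(x)$, gives $f(x)\le3\delta$.

Take an unreached target $v$ and a path in $\Gamma$ from $R_0$ to $v$. Let $x$
be the first vertex of this path with $f(x)>4\sqrt\delta$, and call this
Case 1. If there is no such vertex, let $x=v$, and call this Case 2. In both
cases $d(x,R)>k_1$, so $B_{k_1}(x)\subseteq\Omega\setminus(R\cup S)$.

Consider any $y$ with $B_N(y)\subseteq B_r(x)$. By Lemma \ref{Lem:Local}(c),
$|f(y)-f(x)|\le2\delta$. In Case 1, $x$ is not the first vertex of the path,
since $f$ vanishes on $R_0$. Comparing $x$ with its predecessor gives
$f(x)\le4\sqrt\delta+2\delta$. Hence in both cases
\begin{equation}
\label{Equ:f}
f(y)\le4\sqrt\delta+4\delta\le6\sqrt\delta .
\end{equation}
A path to $R\cup S$, stopped when it first gets there, connects to one of the
two sets while avoiding the other. So Harris' inequality,
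Lemma \ref{Lem:Local}(c) and (\ref{Equ:Hit}) give
\[
f(y)g(y)\le\Pbb_q\left(B_N(y)\nlr R\cup S\mbox{ in }\Omega\right)\le5\delta .
\]
In Case 1 we also have $f(y)>4\sqrt\delta-2\delta\ge3\sqrt\delta$, and
therefore
\begin{equation}
\label{Equ:g}
g(y)\le2\sqrt\delta .
\end{equation}

\medskip\noindent
\emph{The step.} Reveal $\sigma$ inside $\ell$ disjoint balls of radius $N$
contained in $B_r(x)$. These edges are unrevealed by (I2), because
$d(x,R)>k_1\ge3r$. With probability at least $1-\varepsilon/2$, one of the
balls has all its edges $\sigma$-open. Choose such a ball $B_N(y)$. Explore the
set $Q$ of vertices connected to it by $\omega$ in $\Omega\setminus(R\cup S)$.
Then reveal $\xi$ on the edges between $Q$ and $R$. The step \emph{succeeds} if
the ball was found, one of these edges is $\xi$-open and, in Case 1, $Q$ is
adjacent to $S$.

Let $T$ be the number of edges between $Q$ and $R$. By (I2), $Q$ has the same
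law as under $\Pbb_q$, so $\Ebb[(1-q)^T]=f(y)$. By (\ref{Equ:Jensen}) and
(\ref{Equ:f}), all $T$ edges are $\xi$-closed with probability at most
$(6\sqrt\delta)^\beta$. The probability that $Q$ is not adjacent to $S$ is at
most $g(y)$. By (\ref{Equ:g}) and (\ref{Equ:Delta}), the step thus succeeds
with conditional probability at least $1-\varepsilon$.

After a success we replace $R$ by $R\cup Q$. The set $Q$ has at least $N$
vertices and is connected in $\omega\cup\sigma$, so (I1) persists. So does
(I2), since now $B_r(x)\subseteq B_{2r}(R)$.

In Case 1 the number of edges between $R$ and $S$ has increased. In Case 2 the
target $v$ has been reached. The procedure therefore makes at most $2t$ steps,
and it stops without failure with probability at least $(1-\varepsilon)^{2t}$.
If at that time $t$ edges join $R$ to $S$, then $\Psi(S)\ge t$ by (I1).

\medskip\noindent
\emph{Touching near the targets.} Suppose instead that all targets are reached.
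Let $v$ be a target and write $D=B_K(v)\subseteq\Omega$. Each of $R$ and $S$
has at least $N$ vertices in $B_{m+N}(v)$, so Lemma \ref{Lem:Local}(b) gives
\begin{equation}
\label{Equ:RS}
\Pbb_q(R\nlr S\mbox{ in }D)\le3\delta .
\end{equation}
If an edge inside $D$ joins $R$ to $S$, it is a touch. Otherwise, let $Q$ be
the set of vertices connected by $\omega$, in $D\setminus(R\cup S)$, to a
neighbor of $S\cap D$. Let $T$ count the edges between $Q$ and $R\cap D$. Under
$\Pbb_q$, closing these $T$ edges disconnects $R$ from $S$ in $D$. Hence
$\Ebb[(1-q)^T]\le3\delta$ by (\ref{Equ:RS}) and (I2). By (\ref{Equ:Jensen}),
one of them is $\xi$-open with probability at least
$1-(3\delta)^\beta\ge1-\varepsilon$, and this produces a touch inside $D$.

The balls $D$ of different targets are disjoint. These events are therefore
conditionally independent and give different touches. All of them occur with
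conditional probability at least $(1-\varepsilon)^t$. \qed

\noindent
\emph{Proof of Proposition \ref{Prop:Key}:}
This is the sprinkling argument of \cite[Proposition 2.1]{Hut} and
\cite[Section 2]{DERST}. Let $\omega$ and $\zeta$ be independent percolations
on $\Omega$ with parameters $p'$ and $\eta$, so that $\omega\cup\zeta$ has
parameter $p$. Let $S$ be the set $C_\Omega(X)$ in $\omega\cup\zeta$. Let
${\cal E}$ be the event that $S$ is $t$-exposed and that $\Psi(S)$, computed in
$\omega$, is at least $t$.

The event $\{S=S_0\}$ depends only on edges with an endpoint in $S_0$, while
$\Psi(S_0)$ depends only on the other edges. So Lemma \ref{Lem:Touches} gives
\[
\Pbb({\cal E})\ge(1-\eta)^{t/2}\;\Pbb(S\mbox{ is $t$-exposed}).
\]

For an upper bound, let $Y$ be the set $C_\Omega(R_0)$ in $\omega$. Let $M$ be
the set of vertices connected to $X\setminus Y$ by $\omega\cup\zeta$ in
$\Omega\setminus Y$. On ${\cal E}$ the set $S$ misses $R_0$, so it misses $Y$,
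and hence $S=M$. Thus on ${\cal E}$ there are at least $t$ edges between $M$
and $Y$, and all edges between $M$ and $Y$ are $\zeta$-closed. The pair $(Y,M)$
is determined without looking at $\zeta$ on edges with an endpoint in $Y$.
Hence $\Pbb({\cal E})\le(1-\eta)^t$. The proposition follows with
$e^{-c_0}=(1-\eta)^{1/2}$. \qed

\section{Exponential decay of the boundary of a finite cluster}
\label{Sec:Pete}

\emph{Proof of Theorem \ref{Thm:Pete}:}
We always have $|\partial_k^+C|\le|B_{k+1}|\,|C|$. If $G$ is nonamenable, then
$\Pbb_p(n\le|C|<\infty)$ decays exponentially in $n$ for every $p>p_c$
\cite[Theorem 1.1]{HH}, and the theorem follows for every $k$.

Let $G$ be amenable, so that $p>p_u$. Take any $k\ge k_*$ and apply
Proposition \ref{Prop:Key} with $m=k+1$, $\Omega=V$ and $X=\{o\}$. For $R_0$ we
take the union of the infinite components of $V\setminus B_L$, where $L$ is
large. Then $V\setminus R_0$ is finite.

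Suppose that $B_k(C)\subseteq B_L$ and that
$|\partial_k^+C|\ge n>N|B_{k+1}|$. Then $|C|\ge N$. Let $\Gamma$ be the union
of the infinite components of $V\setminus B_k(C)$. Its vertices are deep, and
each is joined to $R_0$ inside $\Gamma$. The vertices of
$\partial_k^+C\subseteq\Gamma$ are close. So $C$ is $t$-exposed with
$t=\lceil n/|B_{2K}|\rceil$, and
\[
\Pbb_p\left(B_k(C)\subseteq B_L,\ |\partial_k^+C|\ge n\right)
\le\exp\left(-c_0n/|B_{2K}|\right).
\]
Letting $L\to\infty$ proves the bound for $n>N|B_{k+1}|$. Since
$\Pbb_p(|C|<\infty)<1$, the remaining values of $n$ are covered by decreasing
the constant. \qed

\noindent
\emph{Proof of Corollary \ref{Cor:Droplet}:}
Let $k$ and $c$ be as in Theorem \ref{Thm:Pete}, and let $a$ be the constant in
the lower bound of (\ref{Equ:Volume}). The conditional probability is at most
$e^{-(cA-a)\Phi(n)}$. Take $A=(a+1)/c$. \qed

\section{Slabs and local uniqueness}
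\label{Sec:Slab}

In this section we use the first alternative in (E3). Lemma \ref{Lem:Cut}
supplies the paths that stay close to the cluster.

\medskip\noindent
\emph{Proof of Theorem \ref{Thm:Slab}:}
Let $p>p_u$. Choose $\lambda$ such that $H$ is $\lambda$-presented and its
edges join vertices at distance at most $\lambda$ in $G$. Put
$k=k_*+\lambda^2$ and $m=k+\lambda+\lambda^2$, let $K$ be given by
Proposition \ref{Prop:Key}, and let $\Omega=B_{K+\lambda^2}(H)$. We show that
there is percolation in $\Omega$ at $p$.

Let $(\gamma_i)_{i\in\Zbold}$ be a geodesic of $H$. For $n\ge N$, let
$X=B_\lambda(\{\gamma_i:|i|\le n\})$. This is a connected subset of $\Omega$,
so $S=C_\Omega(X)$ is connected.

Suppose that $S$ is finite. The vertices of $H$ belonging to $B_k(S)$ induce a
finite subgraph of $H$. Let $W$ be its component containing
$\gamma_{-n},\ldots,\gamma_n$. Let $U$ be the infinite component of
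$H\setminus W$. The complement of $U$ in $H$ is finite and connected in $H$.
Let $\Pi$ be the set of vertices of $U$ having an $H$-neighbor outside $U$.
That neighbor must be in $W$, so
\[
k<d(x,S)\le k+\lambda\qquad\forall\,x\in\Pi .
\]
Thus all vertices of $\Gamma=B_{\lambda^2}(\Pi)$ are deep and close. By
Lemma \ref{Lem:Cut}, applied in $H$, the set $\Gamma$ is connected in $G$.

Let $j>n$ be the least positive index with $\gamma_j\in U$. Then
$\gamma_j\in\Pi$. In the same way, $\Pi$ contains some $\gamma_i$ with $i<0$.
These two vertices are at distance more than $j$ in $H$, so
Lemma \ref{Lem:Cut} gives $|\Pi|\ge j/\lambda$. Therefore $S$ is $t$-exposed to
$R_0=B_N(\gamma_j)$ in $\Omega$, with $t=\lceil j/(\lambda|B_{2K}|)\rceil$.
Summing Proposition \ref{Prop:Key} over the possible values of $j$, we get
\[
\Pbb_p\left(|C_\Omega(X)|<\infty\right)
\le\sum_{j>n}\exp\left(-\frac{c_0\,j}{\lambda|B_{2K}|}\right),
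\]
which is less than $1$ for large $n$. Hence $p_c(\Omega)\le p$.

Since $p_c(B_r(H))$ is nonincreasing in $r$, the first assertion follows. The
second holds because $p_c(B_r(H))\ge p_c(G)$ for all $r$. \qed

The proof of Theorem \ref{Thm:Unique} has two parts. We first show that a long
cluster passes near most points of a fixed geodesic. Two long clusters must
then be near each other at many points of that geodesic, which is very
unlikely.

Let $G$ be one-ended and $\lambda$-presented, and let $p>p_u$. Put
$L=\lfloor n/100\rfloor$, and fix a geodesic $\gamma$ with $L$ vertices
starting at $o$. Call $x\in B_L$ \emph{long} if $C_{B_n}(x)$ contains a vertex
at distance $n$ from $o$.

\begin{Lemma}
\label{Lem:Dense}
There are $w$ and $c_1>0$ such that the following holds for all large $n$ and
all $x\in B_L$. With probability at least $1-e^{-c_1n}$, either $x$ is not
long, or at least $3L/4$ vertices of $\gamma$ are within distance $w$ of
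$C_{B_n}(x)$.
\end{Lemma}

\proof We begin with a geometric fact. For any vertex $a$ and any $D>0$,
\begin{equation}
\label{Equ:End}
\mbox{all vertices outside $B_{2D}(a)$ lie in one component of
$V\setminus B_D(a)$.}
\end{equation}
To see this, take a bi-infinite geodesic through a vertex $v$ with
$d(v,a)>2D$. If both of its halves met $B_D(a)$, we would have
$2(d(v,a)-D)\le2D$, which is false. So $v$ lies in an infinite component of
$V\setminus B_D(a)$, and there is only one such component.

Put $k=k_*+\lambda$ and $m=k+1+\lambda$, let $K$ be given by
Proposition \ref{Prop:Key}, and let $\Omega=B_n$. Let $w>k+5$, and let $n$ be
large compared with $w$ and $K$. Let $\hat\gamma$ be the walk which follows a
fixed geodesic from $x$ to $o$ and then follows $\gamma$. It stays in $B_L$ and
has at most $2L$ vertices.

Write $S=C_\Omega(x)$. Suppose that $x$ is long and that more than $L/4$
vertices of $\gamma$ are at distance greater than $w$ from $S$. Call a
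component $U$ of $V\setminus B_k(S)$ a \emph{hole} if it contains such a
vertex, and put $\ell_U=|U\cap\gamma|$. A hole contains the ball of radius
$w-k$ around that vertex. Consequently
\[
\ell_U\ge w-k,\qquad \sum_U\ell_U>L/4,
\]
and there are at most $L/(w-k)$ holes.

For a hole $U$, let $\Pi_U$ be the set of its vertices at distance $k+1$ from
$S$. Let $a_U\in\Pi_U$ be the first vertex of $\hat\gamma$ in $U$, and put
$D=\ell_U/5$. We claim that $\Pi_U\not\subseteq B_D(a_U)$. Otherwise each
component of $V\setminus B_D(a_U)$ would lie in $U$ or in $V\setminus U$. By
(\ref{Equ:End}), one of these two sets would then have diameter at most
$4D<\ell_U-1$. This is impossible, since $U$ contains $\ell_U$ vertices of a
geodesic, and $S\subseteq V\setminus U$ has diameter at least $n-L\ge\ell_U$.

Both $U$ and $V\setminus U$ are connected. By Lemma \ref{Lem:Cut} and the
claim, there is a sequence of at least $\ell_U/(5\lambda)$ distinct vertices of
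$\Pi_U\cap B_D(a_U)$ which starts at $a_U$ and has steps of length at most
$\lambda$. Different holes give disjoint sequences, so together the sequences
have at least $L/(20\lambda)$ vertices. Let $\Gamma$ be the
$\lambda$-neighborhood of their union. As $\Gamma\subseteq B_{2L+\lambda}$, all
its vertices are deep and close. Each is joined inside $\Gamma$ to some $a_U$.
Hence $S$ is $t$-exposed to $R_0$ in $\Omega$, where
\[
R_0=\bigcup_UB_N(a_U),\qquad
t=\left\lceil\frac{L}{20\lambda|B_{2K}|}\right\rceil .
\]

The set $R_0$ is determined by at most $L/(w-k)$ vertices of $\hat\gamma$.
Since $t$ does not depend on $w$, we can fix $w$ so large that, for all large
$n$, the number of possibilities for $R_0$ is at most
\[
\sum_{j\le L/(w-k)}\binom{2L}{j}\le e^{c_0t/2}.
\]
By Proposition \ref{Prop:Key} and a union bound, the event we started from has
probability at most $e^{-c_0t/2}$. \qed

\noindent
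\emph{Proof of Theorem \ref{Thm:Unique}:}
Balls grow at most exponentially. So we can choose $c_2\in(0,1/200)$ such that
$|B_{c_2n}|\le e^{c_1n/2}$ for large $n$. With probability at least
$1-e^{-c_1n/2}$, the conclusion of Lemma \ref{Lem:Dense} then holds for all
$x\in B_{c_2n}$.

Fix $u$ with $\Pbb_p({\cal U}(z,w,u))\ge99/100$, and call $z$ \emph{bad} if
${\cal U}(z,w,u)$ fails. On the event above, suppose that two long vertices of
$B_{c_2n}$ are not connected in $B_n$. Then at least $L/2$ vertices of $\gamma$
are within distance $w$ of both their clusters. For large $n$, all these
vertices are bad.

Split $\gamma$ into $2u+2$ classes according to position modulo $2u+2$. Within
a class, vertices are bad independently. If half of $\gamma$ is bad, then half
of some class is bad. For a class of size $s$, this has probability at most
$2^s100^{-s/2}=5^{-s}$, and $s\ge\lfloor L/(2u+2)\rfloor$. The total
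probability of failure is thus exponentially small in $n$, and the theorem
holds for any small enough $c\le c_2$. \qed

\section{A Cayley graph in which finite sets cannot be brought close}
\label{Sec:Touch}

In this section Cayley graphs have edges $\{g,gs\}$, so that left
multiplications are automorphisms. The idea is to find a group in which every
ball lies in a product of two finite subgroups. The smallest instance of this
obstruction is Koz\'akov\'a's example in \cite{BST}, which rules out distance
$1$. Our group is modeled on topological full groups, where factorizations into
two locally finite subgroups are known; see \cite{Mat}.

\begin{Lemma}
\label{Lem:Group}
There is an infinite finitely generated group $\bar G$ with the following
property. For every $j\ge1$ there are $m_j\ge1$ and finite subgroups $F,F'$,
each generated by elements of word length at most $m_j$, such that every
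element of length at most $jm_j$ lies in $F'F$.
\end{Lemma}

\proof The group will act on $\Zbold\times\{1,\ldots,6\}$, viewed as a row of
columns indexed by $\Zbold$. For $Q\subseteq\Zbold$ and $\pi\in\Alt(6)$, let
$\pi_Q$ apply $\pi$ to each column in $Q$. If all elements of $Q$ have the same
parity and $\rho\in\Alt(12)$, let $\rho_Q$ apply $\rho$ to each pair of columns
$(z,z+1)$ with $z\in Q$. We call the individual factors \emph{gates}, and $z$
the position of the gate.

Say that $Q$ is \emph{available} in a group of permutations if that group
contains $\pi_Q$ for all $\pi\in\Alt(6)$. We use two rules.
\begin{itemize}
\item[(i)] Available sets are closed under intersections, differences and
unions. Indeed, $[\pi_Q,\pi'_{Q'}]=[\pi,\pi']_{Q\cap Q'}$, and $\Alt(6)$ is
perfect.
\item[(ii)] Suppose that the group contains $\rho_I$ for all $\rho\in\Alt(12)$,
that $Q\subseteq I$, and that one of $Q$ and $Q+1$ is available. Then the group
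contains all $\rho_Q$, so both are available. Indeed, conjugation by the
elements $\rho_I$ shows that the $\rho$ for which $\rho_Q$ is in the group form
a normal subgroup of the simple group $\Alt(12)$, and this subgroup is
nontrivial.
\end{itemize}
Each use of a rule multiplies the relevant word lengths by at most an absolute
constant.

\medskip\noindent
\emph{The group.} Let $N_0=2$, and let $N_{j+1}$ be a multiple of $2N_j$, to be
chosen below. The \emph{level} of a nonzero even integer is the largest $j$ for
which $N_j$ divides it. Let
\[
P=\{z:z\mbox{ has odd level}\},\qquad
P'=\bigcup_{j\ge0}\left(N_{j+1}\Zbold+N_{j+1}/2\right).
\]
The group $\bar G$ is generated by all $\rho_{2\Zbold}$, $\rho_{2\Zbold+1}$,
$\pi_P$ and $\pi_{P'}$. It is infinite: swapping two columns is an even
permutation, and the product of the swaps on $2\Zbold$ and on $2\Zbold+1$ has
infinite order. By (i) and (ii), translates of sets available in $\bar G$ are
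available in $\bar G$.

Let $P_j=P$ for odd $j$, and $P_j=\Zbold\setminus P$ for even $j$. Define
\[
Y_j=N_j\Zbold\setminus P_j,\qquad Y'_j=N_j\Zbold\cap P_j\cap P'.
\]
These are disjoint sets of multiples of $N_{j+1}/2$, and in particular of even
integers. The set $Y_j$ lies in $N_{j+1}\Zbold$ and contains all integers of
level $j+1$. The set $Y_j'$ contains $N_{j+1}\Zbold+N_{j+1}/2$. So both have
bounded gaps, and
\[
N_{j+1}\Zbold=Y_j\cup(Y_j+N_{j+1}).
\]
By induction, $N_j\Zbold$, $Y_j$ and $Y_j'$ are available in $\bar G$, by a
sequence of rules which depends only on $N_0,\ldots,N_j$.

Fix $j$ and write $Y=Y_j$, $Y'=Y_j'$. Let $F$ be generated by all the elements
\[
\rho_{2\Zbold\setminus Y},\quad \rho_{2\Zbold+1},\quad
\pi_P,\quad\pi_{P'},\quad\pi_Y,\quad\pi_{Y+1}.
\]
Define $F'$ by the same list, with $\rho_{2\Zbold\setminus Y'}$ in place of
$\rho_{2\Zbold\setminus Y}$. All these elements have word length at most some
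$m_j$ which depends only on $N_0,\ldots,N_j$. We may therefore choose the
sequence recursively so that $N_{j+1}\ge10jm_j$.

The group $F$ moves no point between columns $z$ and $z+1$ when $z\in Y$, so
its orbits have bounded size. A finitely generated permutation group with
orbits of bounded size is finite, because it has only finitely many
homomorphisms to each finite symmetric group. Thus $F$ is finite, and so is
$F'$.

\medskip\noindent
\emph{The factorization.} In both $F$ and $F'$, the sets $2\Zbold$,
$2\Zbold+1$, $P$, $P'$, $Y$ and $Y+1$ are available. For $0<|i|<N_{j+1}/2$, the
set $Y+i$ misses $Y\cup Y'$. Applying (ii) repeatedly, leftwards from $Y$ and
rightwards from $Y+1$, we see that $Y+i$ is available in both groups. So is
$W_i=Y+\{-i,\ldots,i\}$, for $0\le i<N_{j+1}/2$.

Let $g=s_n\cdots s_1$ be a product of $n\le N_{j+1}/10$ generators. Write
$s_i=a_ib_i$, where $a_i$ consists of the gates of $s_i$ with position in
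$W_{2i}$, and $b_i$ consists of the other gates. Since $W_{2i}$ contains $Y$
and misses $Y'$, rules (i) and (ii) give $a_i\in F'$ and $b_i\in F$.

The element $a_i$ moves only columns within distance $2i+1$ of $Y$. For $i'>i$,
the element $b_{i'}$ moves only columns at distance at least $2i+2$ from $Y$.
So $a_i$ and $b_{i'}$ commute, and
\[
g=(a_n\cdots a_1)(b_n\cdots b_1)\in F'F .
\]
Since $N_{j+1}/10\ge jm_j$, this proves the lemma. \qed

\noindent
\emph{Proof of Theorem \ref{Thm:Touch}:}
The group $\bar G$ of Lemma \ref{Lem:Group} has arbitrarily large finite
subgroups, since $|F'||F|$ is at least the size of the ball of radius $j$. In
particular it is not virtually abelian. Leemann and de la Salle \cite{LS}
proved that every finitely generated group which is not virtually abelian has a
locally finite Cayley graph whose only automorphisms are the left
multiplications. Let $G$ be such a graph for $\bar G$. From now on, lengths and
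balls refer to $G$.

The old and new word metrics agree up to a constant factor. So, given $c$,
Lemma \ref{Lem:Group} with $j$ large provides an integer $s$ and finite
subgroups $F,F'$, generated by elements of length at most $s$, such that
$B_{2s+c}\subseteq F'F$. The finite sets $A=B_s(F)$ and $B=B_s(F')$ are then
connected.

Suppose that $d(gA,B)\le c$ for some $g\in\bar G$. There are $h\in F$ and
$h'\in F'$ with $d(gh,h')\le2s+c$. This means that $h'^{-1}gh\in F'F$, and so
$g\in F'F$. Therefore $gF$ meets $F'$, and $gA$ meets $B$. \qed

\end{document}
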